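\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumi}{\sum_{i=1}^m}
\newcommand{\intO}{\int_\Omega}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\ee}{\mathbf e}

\title[Optimal growth rate for reaction-diffusion systems]{The optimal growth rate for mass controlled reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

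\begin{abstract}
We determine the largest growth rate for which preservation of non-negativity and control of the total mass force a semilinear reaction-diffusion system to have global classical solutions. This rate $r_*$ depends only on the dimension and on the ratio of the extreme diffusion coefficients, and it is given by an eigenvalue problem for the Ornstein--Uhlenbeck operator. Solutions are global under an intermediate sum condition of any order $r\le r_*$, the endpoint included. For every $r>r_*$ and every smooth bounded domain, we construct an autonomous system of growth $r$ which blows up in finite time. If $r$ is an integer, this system can be a mass conserving, detailed balanced chemical reaction network. As the diffusion ratio tends to infinity, $r_*$ decreases to $3$ in dimension one and to $2$ in all higher dimensions. The main tool is a monotonicity formula built on the self-similar solution of Barenblatt's filtration equation.
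\end{abstract}

\maketitle
\noindent{\small\textbf{Classification AMS 2020:} 35A01, 35B33, 35B44, 35K57, 35Q92.}

\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\ge1$, be a bounded domain with smooth boundary. We consider concentrations $u=(u_1,\dots,u_m)$ which evolve according to
\begin{equation}\label{sys}
\begin{cases}
\pa_tu_i-d_i\Delta u_i=f_i(x,t,u), & x\in\Omega,\ t>0,\\
\nabla u_i\cdot\nu=0, & x\in\pa\Omega,\ t>0,\\
u_i(x,0)=u_{i,0}(x), & x\in\Omega,
\end{cases}
\end{equation}
with constants $d_i>0$ and data $0\le u_{i,0}\in L^\infty(\Omega)$. Our hypotheses on the reactions are the following.
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
\item\label{A1} (Regularity and quasi-positivity) On bounded subsets of $\overline\Omega\times\R_+\times\R_+^m$, each $f_i$ is Lipschitz in $u$ and H\"older continuous in $(x,t)$. Moreover, $f_i\ge0$ whenever $u_i=0$.
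\item\label{A2} (Mass control) There are $k_0\ge0$ and $k_1\in\R$ with
\[
\sumi f_i(x,t,u)\le k_0+k_1\sumi u_i .
\]
\item\label{A3} (Intermediate sum condition of order $r$) There are $C,\ell>0$ and a lower triangular matrix $(\alpha_{ij})$, with $\alpha_{ij}\ge0$ and $\alpha_{ii}>0$, such that for all $i$
\[
\sum_{j=1}^i\alpha_{ij}f_j(x,t,u)\le C(1+|u|)^r,\qquad f_i(x,t,u)\le C(1+|u|)^\ell .
\]
\end{enumerate}
The exponent $\ell$ is arbitrary. In particular, \eqref{A3} holds if the reactions have growth $r$, that is,
\begin{equation}\label{growth}
|f_i(x,t,u)|\le C(1+|u|^r),\qquad i=1,\dots,m.
\end{equation}

Since the examples of Pierre and Schmitt \cite{PS97}, it has been known that \eqref{A1} and \eqref{A2} do not exclude blow-up, and one asks how large $r$ may be. Morgan \cite{Mor} obtained global existence for $r<1+2/n$. Quadratic growth was settled in all dimensions in \cite{CGV,Sou,FMT}, after early work of Kanel \cite{Kan}, and \cite{FMT} also covers growth $2+\eps$ for some small $\eps$. In dimension one, Sun, Tang and Yang \cite[Theorem 1.1]{STY} proved global existence under \eqref{growth} with $r=3+\eps$, where $\eps>0$ depends on the parameters in an unspecified way. Yang, Kostianko, Sun, Tang and Zelik \cite{YKSTZ} extended this to \eqref{A3} by means of a Morrey estimate, which they expected to hold in every dimension. Quadratic intermediate sums were treated for $n\le4$ by Bouton, Desvillettes and Dietert \cite{BDD}. Larger exponents are admissible when the $d_i$ are close to each other \cite{CDF}. In the opposite direction, Pierre and Schmitt \cite{PS23} found blow-up for each $r>2$ in sufficiently high dimension, and for particular exponents in dimensions one to three, with suitably chosen diffusion coefficients.

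\medskip
To our knowledge, the threshold has not been identified for any fixed dimension and fixed unequal diffusion coefficients. We identify it in all cases. Put
\[
a=\min_i d_i,\qquad b=\max_i d_i,\qquad \kappa=b/a .
\]
We assume $\kappa>1$, since otherwise the maximum principle bounds $\sum_iu_i$. Let $\mu_\inn(R)$ and $\mu_\out(R)$ be the first Dirichlet eigenvalues of the Ornstein--Uhlenbeck operator
\[
\mathscr O=-\Delta+\tfrac12x\cdot\nabla\quad\text{in } L^2(e^{-|x|^2/4}dx)
\]
on $\{|x|<R\}$ and on $\{|x|>R\}$, respectively. By Lemma \ref{lem:exp}, exactly one pair $R>0$, $\sigma\in(0,\min\{1,n/2\})$ satisfies
\begin{equation}\label{sigma}
\mu_\inn(\sqrt\kappa\,R)=\mu_\out(R)=1-\sigma .
\end{equation}
We define
\[
r_*=r_*(n,\kappa):=1+\frac1\sigma .
\]
As $\kappa$ increases from $1$ to $\infty$, this number decreases continuously and strictly from $\infty$ to $\max\{2,1+2/n\}$.

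\begin{theorem}[Global classical solutions up to the optimal rate]\label{th1}
Assume \eqref{A1}, \eqref{A2} and \eqref{A3} with $r\le r_*(n,\kappa)$. Then, for all bounded non-negative initial data, \eqref{sys} has a unique global classical solution. If $k_0=k_1=0$ or $k_1<0$, then
\[
\sup_{t>0}\|u(t)\|_{L^\infty(\Omega)}<\infty .
\]
\end{theorem}

\begin{theorem}[Blow-up above the optimal rate]\label{th2}
Let $\Omega$, $m\ge2$ and $d_1,\dots,d_m$ be given, and let $r>r_*(n,\kappa)$. There are autonomous nonlinearities of class $C^2$ which satisfy \eqref{A1}, \eqref{growth} and $\sum_if_i\le0$, and positive continuous initial data, such that the solution of \eqref{sys} blows up in finite time. If $m\ge3$, one can have $\sum_if_i=0$.
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item The best $\eps$ in \cite[Theorem 1.1]{STY} is $r_*(1,\kappa)-3$. It is attained, and it does not depend on $\Omega$, $m$ or $k_0$.
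\item Global existence holds for \emph{all} diffusion coefficients and all nonlinearities satisfying \eqref{A1}--\eqref{A3} if and only if $r\le3$ when $n=1$, and $r\le2$ when $n\ge2$. In particular, a quadratic intermediate sum condition suffices in every dimension.
\end{itemize}
\end{remark}

We outline the proof of Theorem \ref{th1}. The functions $z=\sum_iu_i$ and $w=\sum_id_iu_i$ satisfy $az\le w\le bz$ and, up to lower order terms, $\pa_tz\le\Delta w$. In the spirit of the duality method \cite{PS97,CDF}, we test this inequality, backward in time, with a solution of
\[
\pa_s\Phi=\max\{a\Delta\Phi,\,b\Delta\Phi\}.
\]
This is Barenblatt's equation of elasto-plastic filtration. Its self-similar solution, studied by Kamin, Peletier and V\'azquez \cite{KPV}, decays at the anomalous rate $s^{\sigma-n/2}$. We obtain a monotonicity formula and the Morrey bound
\[
\int_{\Omega\cap B(x,\rho)}z\le C\rho^{n-2\sigma}.
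\]
As in \cite{STY,YKSTZ}, we then combine an interpolation inequality with the $L^p$-energies of \cite{MT,FMTY}. This suffices for $r<r_*$.

At $r=r_*$ the Morrey bound is scale invariant, and we need its constant to be small at small scales. We prove this by a rescaling argument of the kind familiar from geometric flows \cite{Str}. If smallness failed, the rescaled limit would give equality in the monotonicity formula. The slow and the fast species would then be completely segregated, and $w/z$ would jump across a paraboloid. A local energy estimate excludes this jump.

The profiles for Theorem \ref{th2} are obtained by smoothing the segregated configuration, which is possible as soon as $r>r_*$. They generalize the self-similar ansatz of \cite{PS97,PS23}.

\medskip
One may hope that chemical structure raises the threshold. A network of reversible reactions $y_\varrho\rightleftharpoons y_\varrho'$, with $y_\varrho,y_\varrho'\in\mathbb Z_+^m$ and rate constants $k^\pm_\varrho>0$, gives the mass action nonlinearity
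\begin{equation}\label{MA}
f(u)=\sum_\varrho\big(k_\varrho^+u^{y_\varrho}-k_\varrho^-u^{y_\varrho'}\big)(y_\varrho'-y_\varrho).
\end{equation}
The network is \emph{detailed balanced} if all terms of the sum vanish at one point $u^*\in(0,\infty)^m$. The entropy inequality $\sum_if_i(u)\log(u_i/u_i^*)\le0$ then holds, and global renormalized solutions exist \cite{Fis}. Whether classical solutions are global is a well-known open problem; see \cite{AKT} for a recent account. Our last result gives a negative answer, with the same threshold.

\begin{theorem}[Blow-up for detailed balanced networks]\label{th3}
Let $0<a<b$, and let $r>r_*(n,b/a)$ be an integer. There is a detailed balanced network \eqref{MA}, with exactly $r$ molecules on each side of each reaction and with diffusion coefficients in $\{a,b\}$, which has the following property. On every smooth bounded domain $\Omega\subset\R^n$, some solution of \eqref{sys} with positive continuous initial data blows up in finite time.
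\end{theorem}

Thus trimolecular networks can blow up in every dimension $n\ge2$, and networks of order four in dimension one. Our networks have many species and their rate constants are not explicit. The theorem does not decide the behaviour of a prescribed network, such as a single reversible reaction.

\begin{example}
Let $n=3$. The functions $|x|-2/|x|$ and $1-\sum_{k\ge1}\frac{(|x|^2/4)^k}{(4k^2-1)k!}$ solve $\mathscr OG=G/2$, and each vanishes on exactly one sphere. Hence $r_*(3,\kappa)\ge3$ if and only if $\kappa\le\kappa_3$, where
\[
\sum_{k\ge1}\frac{(\kappa_3/2)^k}{(4k^2-1)\,k!}=1,\qquad \kappa_3\approx4.51 .
\]
For $\kappa\le\kappa_3$, all systems satisfying \eqref{A1}--\eqref{A3} with $r=3$ are global in three dimensions. This includes the reaction $\alpha\,\mathcal U+\beta\,\mathcal V\rightleftharpoons3\mathcal W$, treated for $n=1$ in \cite{STY}. For each $\kappa>\kappa_3$, some trimolecular detailed balanced network blows up.
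\end{example}

\noindent\textbf{Organization of the paper.} Section \ref{sec2} contains the monotonicity formula and the proof of Theorem \ref{th1}. In Section \ref{sec3} we construct self-similar solutions and transfer them to bounded domains. Section \ref{sec4} realizes such solutions by reaction networks.

\smallskip
\noindent\textbf{Notation.}
\begin{itemize}
\item We write $\lambda=n/2-\sigma>0$, and $B(x,\rho)$ is the open ball in $\R^n$.
\item The positive constants $c$ and $C$ may change from line to line.
\end{itemize}

\section{Proof of Theorem \ref{th1}}\label{sec2}

\subsection{Preliminaries}
Under \eqref{A1}, system \eqref{sys} has a unique non-negative classical solution on a maximal interval $[0,T_{\max})$, and this solution is unbounded if $T_{\max}<\infty$; see e.g. \cite[Proposition 3.1]{FMT}. After a shift of the initial time we may assume that $u\in C^{2,1}(\overline\Omega\times[0,T_{\max}))$. Since \eqref{A3} becomes weaker as $r$ grows, we take $r=1+1/\sigma$ throughout this section.

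\begin{lemma}\label{lem:exp}
Equation \eqref{sigma} defines an increasing homeomorphism $\kappa\mapsto\sigma$ from $(1,\infty)$ onto $(0,\min\{1,n/2\})$.
\end{lemma}

\begin{proof}
The operator $\mathscr O$ is unitarily equivalent to a harmonic oscillator. By the usual properties of first eigenvalues, $\mu_\inn$ is continuous and decreases strictly to $0$, while $\mu_\out$ is continuous and strictly increasing. Let $\mu_0=\mu_\out(0+)$. For $n\ge2$ we have $\mu_0=0$, because a point has zero capacity. For $n=1$ we have $\mu_0=1/2$, with eigenfunction $|x|$. The eigenfunction $|x|^2-2n$ shows that $\mu_\inn(\sqrt{2n})=\mu_\out(\sqrt{2n})=1$. Therefore $(\mu_\inn^{-1}(\mu)/\mu_\out^{-1}(\mu))^2$ decreases continuously and strictly from $\infty$ to $1$ as $\mu$ runs through $(\mu_0,1)$, and it is at most $1$ for $\mu\ge1$.
\end{proof}

Next we construct the self-similar solution of \cite{KPV} in the form which we need.

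\begin{lemma}[The dual kernel]\label{lem:kernel}
There are $\rho_0>0$ and a positive radial function $\mathcal F\in C^2(\R^n)$, smooth for $|\xi|\neq\rho_0$, with $|D^j\mathcal F(\xi)|\le Ce^{-c|\xi|^2}$ for $j\le2$, such that $\Phi(x,s)=s^{-\lambda}\mathcal F(x/\sqrt s)$ satisfies
\[
\pa_s\Phi=a\Delta\Phi<0\quad\text{for }|x|<\rho_0\sqrt s,\qquad
\pa_s\Phi=b\Delta\Phi>0\quad\text{for }|x|>\rho_0\sqrt s .
\]
Moreover, $\mathcal F(\xi)\le C|\xi|^{-2\sigma}e^{-|\xi|^2/(4b)}$ for $|\xi|\ge\rho_0$.
\end{lemma}

\begin{proof}
The function $s^{-\lambda}F(|x|^2/(4ds))$ solves $\pa_s\Phi=d\Delta\Phi$ exactly when
\begin{equation}\label{kummer}
yF''+(\tfrac n2+y)F'+\lambda F=0 .
\end{equation}
An integration by parts shows that \eqref{kummer} has the positive solutions
\[
F_\inn(y)=\int_0^1e^{-yt}t^{\lambda-1}(1-t)^{\sigma-1}dt,\qquad
F_\out(y)=\int_1^\infty e^{-yt}t^{\lambda-1}(t-1)^{\sigma-1}dt .
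\]
For either of them, $h=y^\lambda F$ satisfies
\[
yh''+(\tfrac n2-2\lambda+y)h'+\lambda(1-\sigma)h/y=0,
\]
so every critical point of $h$ is a strict local maximum. The function
\[
h_\inn(y)=\int_0^ye^{-t}t^{\lambda-1}(1-t/y)^{\sigma-1}dt
\]
vanishes at $0$ and tends to $\Gamma(\lambda)$ at infinity. It does so from above, since $(1-t/y)^{\sigma-1}\ge1+(1-\sigma)t/y$. The function $h_\out$ tends to $0$ at both ends, because $F_\out(y)\le Cy^{-\sigma}e^{-y}$ for $y\ge1$, and $F_\out(y)\le Cy^{-\beta}$ for any fixed $\beta$ with $\max\{0,\frac n2-1\}<\beta<\lambda$. Consequently, in both cases $yF'+\lambda F$ has exactly one zero, which we call $y_\inn$ or $y_\out$, and it passes there from positive to negative values.

By \eqref{kummer}, $G=e^y(yF'+\lambda F)$ satisfies $yG''+(\frac n2-y)G'+(1-\sigma)G=0$. With $y=|x|^2/4$ this reads $\mathscr OG=(1-\sigma)G$. Now $G_\inn$ is smooth and positive on $\{y<y_\inn\}$, while $G_\out$ is negative on $\{y>y_\out\}$ and grows at most polynomially, as does its derivative. Both are therefore first eigenfunctions, and \eqref{sigma} gives $y_\inn=\kappa y_\out$. Put $\rho_0^2=4ay_\inn=4by_\out$ and
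\[
\mathcal F(\xi)=\frac{F_\inn(|\xi|^2/(4a))}{F_\inn(y_\inn)}\quad\text{for }|\xi|\le\rho_0,\qquad
\mathcal F(\xi)=\frac{F_\out(|\xi|^2/(4b))}{F_\out(y_\out)}\quad\text{for }|\xi|\ge\rho_0 .
\]
On $|\xi|=\rho_0$ both formulas give $\mathcal F=1$, $\xi\cdot\nabla\mathcal F=-2\lambda$ and $\Delta\mathcal F=0$. Hence $\mathcal F\in C^2$. Finally, $\pa_s\Phi$ has the sign of $-(yF'+\lambda F)$.
\end{proof}

We set $A(\xi)=a$ for $|\xi|\le\rho_0$ and $A(\xi)=b$ for $|\xi|>\rho_0$. Lemma \ref{lem:kernel} gives
\begin{equation}\label{Theta}
\Theta_i(x,s):=\pa_s\Phi-d_i\Delta\Phi=|A(x/\sqrt s)-d_i|\,|\Delta\Phi|\ge0 .
\end{equation}

The next lemma is the algebraic part of the $L^p$-energy method of \cite{MT,FMTY}; see also \cite[Section 4]{STY}. We recall its proof.

\begin{lemma}\label{lem:H}
Assume \eqref{A3}. For every integer $p\ge2$ there is a homogeneous polynomial $H_p$ of degree $p$, comparable to $z^p$ on $\R_+^m$, where $z=\sum_iu_i$, such that for $u\in\R_+^m$ and $\xi_1,\dots,\xi_m\in\R^n$
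\[
\sum_{i,j}d_i\,\pa_{ij}H_p(u)\,\xi_i\cdot\xi_j\ge cz^{p-2}\sum_i|\xi_i|^2,\qquad
\nabla H_p(u)\cdot f(x,t,u)\le Cz^{p-1}(1+z)^r .
\]
\end{lemma}

\begin{proof}
Let $K$ be large, $\vartheta_m=K$ and $\vartheta_i=K\vartheta_{i+1}^{2p-1}$. Put $c_\beta=\prod_j\vartheta_j^{\beta_j^2}$ and $H_p=\sum_{|\beta|=p}c_\beta u^\beta/\beta!$. With $v_i=v_i(\beta)=\vartheta_i^{2\beta_i+1}$ we have
\[
\pa_iH_p=\sum_{|\beta|=p-1}c_\beta\frac{u^\beta}{\beta!}\,v_i,\qquad
\pa_{ij}H_p=\sum_{|\beta|=p-2}c_\beta\frac{u^\beta}{\beta!}\,v_iv_j\,\vartheta_i^{2\delta_{ij}} .
\]
For large $K$ the matrix $\big(\frac{d_i+d_j}2\vartheta_i^{2\delta_{ij}}\big)$ is positive definite, which gives the first inequality. Since $v_i\ge Kv_{i+1}$, back substitution shows that $v$ is a non-negative combination of the rows of $(\alpha_{ij})$ when $K$ is large. This gives the second inequality.
\end{proof}

The following inequality is related to those of \cite{YKSTZ,BDD}. We need a localized version with the scale invariant exponent.

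\begin{lemma}[Interpolation with a Morrey bound]\label{lem:int}
Let $\Omega_0$ be a smooth bounded domain and $p\ge2$. Let $z,\zeta\in C^1(\overline\Omega_0)$ satisfy $z\ge0$, $0\le\zeta\le1$ and
\[
\int_{\Omega_0\cap B(x,\rho)}z\le\eps\rho^{n-2\sigma}\qquad\text{for all }x\in\overline\Omega_0,\ 0<\rho\le\rho_1 .
\]
Then
\[
\int_{\Omega_0}\zeta^2z^{p+1/\sigma}\le C\eps^{1/\sigma}\int_{\Omega_0}\big(\zeta^2z^{p-2}|\nabla z|^2+z^p|\nabla\zeta|^2\big)+C',
\]
where $C$ depends only on $\Omega_0,p,\sigma$, and $C'$ depends in addition on $\eps$ and $\rho_1$.
\end{lemma}

\begin{proof}
For small $\rho$, we can cover $\Omega_0$ with bounded overlap by subsets of diameter less than $\rho$ which are uniformly bi-Lipschitz images of cubes of side $\rho$. Apply on each of them the Poincar\'e inequality for functions vanishing on half of the set. We find $c_0,\rho_2>0$ such that $\|v\|_{L^2}\le C\rho\|\nabla v\|_{L^2}$ whenever $\rho\le\rho_2$ and $|\{v\ne0\}\cap B(x,\rho)|\le c_0\rho^n$ for all $x\in\overline\Omega_0$.

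For $h>0$ let $\rho=(\eps/(c_0h))^{1/(2\sigma)}$. There is $h_0$ such that $\rho\le\min\{\rho_1,\rho_2\}$ for $h\ge h_0$, and then $|\{z>h\}\cap B(x,\rho)|\le c_0\rho^n$. The choice $v=\zeta\min\{(z-h)_+,h\}$ yields
\[
h^2\int_{\{z>2h\}}\zeta^2\le C\Big(\frac\eps h\Big)^{1/\sigma}\Big(\int_{\{h<z<2h\}}\zeta^2|\nabla z|^2+h^2\int_{\{z>h\}}|\nabla\zeta|^2\Big).
\]
Multiply by $h^{p-3+1/\sigma}$ and integrate over $h>h_0$.
\end{proof}

\subsection{A monotonicity formula}
Let $T=T_{\max}\le\infty$ and
\[
z=\sumi u_i,\qquad w=\sumi d_iu_i,\qquad g=k_0+k_1z-\sumi f_i\ge0 .
\]
In the rest of this section we assume
\begin{equation}\label{L1}
\sup_{t<T}\|z(t)\|_{L^1(\Omega)}<\infty,
\end{equation}
and we prove that $u$ is bounded on $\Omega\times(0,T)$. The quantity to be controlled is
\[
\MM(t,s)=\sup_{x_0\in\overline\Omega}\ s^{-\lambda}\int_{\Omega\cap B(x_0,\sqrt s)}z(x,t)\,dx .
\]

We remove the boundary by reflection. Fix a small $\delta\in(0,1)$ and let $\Omega'$ be the $3\delta$-neighbourhood of $\Omega$. Let $\mathsf r:\Omega'\to\overline\Omega$ be the identity on $\overline\Omega$ and the reflection along normals outside. Put $\bar v=v\circ\mathsf r$ in $\Omega'$ and $\bar v=0$ elsewhere, and let
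\[
J=|\det D\mathsf r|,\qquad \mathsf G=J\,(D\mathsf r^\top D\mathsf r)^{-1}.
\]
The differential of the reflection is orthogonal on $\pa\Omega$. Hence $J$ and $\mathsf G$ are Lipschitz in $\Omega'$, with $J=1$ and $\mathsf G=I$ on $\overline\Omega$. By the Neumann condition,
\begin{equation}\label{reflected}
\pa_t(J\bar z)-\nabla\cdot(\mathsf G\nabla\bar w)=J(k_0+k_1\bar z-\bar g)\qquad\text{weakly in }\Omega'\times(0,T).
\end{equation}
Fix $\chi\in C_c^\infty(B(0,2\delta))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,\delta)$. For $x_0\in\overline\Omega$ and $0<s\le\delta^2$ define
\[
E(x_0,t,s)=\int J\chi\,\bar z(t)\,\Phi\,dx,\qquad
\mathcal D(x_0,t,s)=\int J\chi\Big(\sumi\bar u_i(t)\Theta_i+\bar g(t)\Phi\Big)dx\ge0,
\]
where $\chi$ is evaluated at $x-x_0$, and $\Phi,\Theta_i$ at $(x-x_0,s)$.

\begin{lemma}[Monotonicity]\label{lem:mono}
The function $\MM$ is bounded on $[0,T)\times(0,\delta^2]$. There is $C_0$ such that
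\begin{equation}\label{mono}
E(x_0,\tau-s_1,s_1)+\int_{s_1}^{s_2}\mathcal D(x_0,\tau-s,s)\,ds\le E(x_0,\tau-s_2,s_2)+C_0(\sqrt{s_2}-\sqrt{s_1})
\end{equation}
whenever $0<s_1\le s_2\le\min\{\delta^2,\tau\}$ and $\tau-s_1<T$. Moreover, for all $L\ge1$,
\begin{equation}\label{tail}
cs^{-\lambda}\int_{\Omega\cap B(x_0,\sqrt s)}z(t)\le E(x_0,t,s)\le Cs^{-\lambda}\int_{B(x_0,L\sqrt s)}\bar z(t)+Ce^{-cL^2}.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{tail} holds because $\mathcal F>0$. The integral of $\bar z(t)$ over any ball of radius $\sqrt s$ is at most $Cs^\lambda\MM(t,s)$. Summing over a lattice of such balls gives
\begin{equation}\label{gauss}
s^{-\lambda}\int_{|x-x_0|\ge L\sqrt s}\bar z(t)\,e^{-c|x-x_0|^2/s}dx\le Ce^{-cL^2/2}\MM(t,s),\qquad L\ge0 .
\end{equation}
Since $|\mathsf G-JI|\le C|x-x_0|$ and $\nabla\mathsf G$ is bounded,
\[
|\nabla\cdot(\mathsf G\nabla(\chi\Phi))-J\chi\Delta\Phi|\le C\big(|x-x_0||D^2\Phi|+|\nabla\Phi|+\Phi\big)\le Cs^{-\lambda-\frac12}e^{-c|x-x_0|^2/s}.
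\]
We test \eqref{reflected} with $\chi\Phi$, where $s=\tau-t$. By \eqref{Theta} and \eqref{gauss},
\begin{equation}\label{dE}
\frac d{dt}E(x_0,t,\tau-t)+\mathcal D(x_0,t,\tau-t)\le\frac{C}{\sqrt{\tau-t}}\big(1+\MM(t,\tau-t)\big).
\end{equation}
Integrate from $t_0=(\tau-\delta^2)_+$ and take the supremum over $x_0$. The function $\phi(t)=\MM(t,\tau-t)$ then satisfies
\[
\phi(t)\le C\phi(t_0)+C\int_{t_0}^t\frac{1+\phi(t')}{\sqrt{\tau-t'}}\,dt' .
\]
Here $\phi(t_0)\le C\|z(0)\|_{L^\infty}$ if $t_0=0$, and $\phi(t_0)\le\delta^{-2\lambda}\|z(t_0)\|_{L^1}$ otherwise. Gronwall's lemma bounds $\phi$ independently of $\tau$. Now \eqref{dE} gives \eqref{mono}, and \eqref{gauss} gives the second inequality in \eqref{tail}.
\end{proof}

\subsection{Smallness at small scales}
We first study the case of equality in \eqref{mono}. Let $Q=\R^n\times(-4,-1)$ and $\Sigma=\{(x,t)\in Q:|x|=\rho_0\sqrt{-t}\}$.

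\begin{lemma}\label{lem:harnack}
Let $Z,W$ be non-negative Radon measures on $Q$ such that $aZ\le W\le bZ$ and
\[
\pa_tZ=\Delta W\ \text{ in }Q,\qquad W=A(x/\sqrt{-t})\,Z\ \text{ in }Q\setminus\Sigma .
\]
Assume that $Z(\R^n\times I)>0$ for every non-empty open interval $I\subset(-4,-1)$. Then $Z$ and $W$ are functions, and they are locally bounded above and below by positive constants.
\end{lemma}

\begin{proof}
Write $|t|^{n/2}Z$ and $|t|^{n/2}W$ in the variables $\xi=x/\sqrt{-t}$, $\tau=-\log(-t)$, and mollify in $\tau$ only. The resulting $\hat Z,\hat W$ satisfy
\[
\Delta\hat W=\pa_\tau\hat Z+\tfrac12\nabla\cdot(\xi\hat Z),\qquad \hat W=A(\xi)\hat Z\ \text{ for }|\xi|\ne\rho_0 .
\]
All their $\tau$-derivatives satisfy the same relations and are Radon measures in $\xi$, locally uniformly in $\tau$. By interior elliptic regularity, all $\pa_\tau^j\hat W$ lie in $L^p_{\rm loc}(\R^n)$ for some $p>1$. As $\hat Z\le\hat W/a$, the sphere $|\xi|=\rho_0$ carries no mass, and so $\hat Z=\hat W/A$ everywhere. The equation now improves $L^p_{\rm loc}$ to $W^{1,p}_{\rm loc}$. Finitely many Sobolev embeddings give $\pa_\tau^j\hat W\in W^{1,p}_{\rm loc}(\R^n)$ for all $j$ and all $p<\infty$.

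Let $\omega(\xi)=\exp\big(-\int_0^{|\xi|}\frac{\rho}{2A(\rho)}d\rho\big)$ and $V=\omega\hat W$. Then $\nabla\hat W-\frac12\xi\hat Z=\omega^{-1}\nabla V$, and hence
\[
\pa_\tau V=A\Delta V+\tfrac12\xi\cdot\nabla V,\qquad 0\le V\in W^{2,1}_{p,\rm loc}\quad\text{for all }p<\infty .
\]
This equation is uniformly parabolic, with locally bounded measurable coefficients. The Krylov--Safonov Harnack inequality \cite{KS} states that $\sup_{K\times I_1}V\le C\inf_{K\times I_2}V$ for every closed ball $K$ and all compact time intervals with $\max I_1<\min I_2$. The constant does not depend on the mollification. Thus, on a compact cylinder, $V$ is bounded above by a multiple of its mass in a later cylinder, and below by a multiple of its mass in an earlier one. As the mollification is removed, the former mass stays bounded, and the latter stays away from zero if $K$ is large. This proves the lemma.
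\end{proof}

The following lemma is the key to the endpoint $r=r_*$.

\begin{lemma}\label{lem:vanish}
We have $\sup_{t<T}\MM(t,s)\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta>0$, $x_k\in\overline\Omega$, $t_k<T$ and $s_k\to0$ with $E(x_k,t_k,s_k)\ge\eta$. Put $\tau_k=t_k+s_k$. If $\tau_k\le\delta^2$, then \eqref{mono} with $s_2=\tau_k$ gives $\eta\le C(\tau_k^\sigma+\sqrt{\tau_k})$. Hence $\inf_k\tau_k>0$.

\smallskip
\emph{Step 1: a segregated limit.} For large $k$, the function
\[
e_k(s)=E(x_k,\tau_k-s,s)+C_0\sqrt s
\]
is non-decreasing on $[s_k,\sqrt{s_k}]$, with values in $[\eta,C]$. The number of disjoint intervals $[R^2,4R^2]$ in this range tends to infinity. We can therefore choose such intervals with $R_k\to0$ and $e_k(4R_k^2)-e_k(R_k^2)\to0$. By \eqref{mono},
\begin{equation}\label{nodiss}
\int_{R_k^2}^{4R_k^2}\mathcal D(x_k,\tau_k-s,s)\,ds\to0 .
\end{equation}
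Define
\begin{gather*}
U^k(x,t)=R_k^{2\sigma}\,\bar u(x_k+R_kx,\tau_k+R_k^2t),\qquad Z^k=\sum_iU_i^k,\\
E^k(x,t,s)=E(x_k+R_kx,\tau_k+R_k^2t,R_k^2s).
\end{gather*}
Since $2\lambda=n-2\sigma$, the estimates \eqref{tail} hold for $E^k$, $Z^k$ and the domain $\Omega_k=(\Omega-x_k)/R_k$ with the same constants. As $\MM$ is bounded, a subsequence of $U_i^k$ converges weakly-$*$ to a Radon measure $U_i$ on $Q$. Put $Z=\sum_iU_i$ and $W=\sum_id_iU_i$.

By \eqref{nodiss}, both $\Theta_i(x,-t)U_i^k$ and the rescaling of $R_k^{2\sigma+2}\bar g$ tend to zero in $L^1_{\rm loc}(Q)$. The first fact and \eqref{Theta} give $W=A(x/\sqrt{-t})Z$ off $\Sigma$. The second fact and \eqref{reflected} give $\pa_tZ=\Delta W$, because the rescaled coefficients $J$ and $\mathsf G$ tend to $1$ and $I$ in $W^{1,\infty}_{\rm loc}$. Finally, $E^k(0,t,-t)\ge\eta/2$ for $-4<t<-1$ and large $k$. By \eqref{tail} with a large fixed $L$, we get $\int_{B(0,2L)}Z^k(t)\ge c$. So Lemma \ref{lem:harnack} applies to $Z$ and $W$.

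\smallskip
\emph{Step 2: smallness near $\Sigma$.} Along a subsequence there is a unit vector $e$ such that every compact subset of $\{x\cdot e>0\}$ lies in $\Omega_k$ for large $k$. Let
\[
x_*=\sqrt2\rho_0e,\qquad \Omega_0=B(x_*,\rho_0),\qquad I=[-\tfrac52,-\tfrac32].
\]
Then $(x_*,-2)\in\Sigma$, and $\overline\Omega_0\subset\Omega_k$ for large $k$.

Let $L\ge1$ and $0<h\le1/(8L^2)$. For $x\in\overline\Omega_0$, $t\in I$ and $0<s\le h\le s'\le2h$, inequality \eqref{mono} gives
\[
E^k(x,t,s)\le E^k(x,t+s-s',s')+C_0R_k .
\]
We average over $s'$ and use \eqref{tail} to obtain
\[
s^{-\lambda}\int_{\Omega_0\cap B(x,\sqrt s)}Z^k(t)\le Ch^{-\lambda-1}\int_{t-2h}^t\int_{B(x,2L\sqrt h)}Z^k+Ce^{-cL^2}+CR_k .
\]
For fixed $h$ and $L$, each cylinder on the right is contained in one of finitely many closed cylinders of comparable size. These lie in a compact subset of $Q$ which is independent of $h$ and $L$, and on which $Z$ is bounded. Hence, as $k\to\infty$, the upper limit of the first term on the right is at most $CL^nh^\sigma$, uniformly in $(x,t)$. Given $\eps>0$, we choose first $L$ and then $h$. It follows that, for all large $k$ and all $t\in I$, the function $Z^k(t)$ satisfies the hypothesis of Lemma \ref{lem:int} on $\Omega_0$ with $\rho_1=\sqrt h$.

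\smallskip
\emph{Step 3: a local energy estimate.} In $\Omega_0\times I$ we have $\pa_tU_i^k-d_i\Delta U_i^k=F_i^k$, where $F_i^k$ is the rescaling of $R_k^{2\sigma+2}f_i$. Since $2\sigma r=2\sigma+2$, Lemma \ref{lem:H} gives
\[
\nabla H_2(U^k)\cdot F^k\le CZ^k(R_k^{2\sigma}+Z^k)^r\le C\big(1+(Z^k)^{2+1/\sigma}\big).
\]
Let $\zeta=\zeta_0^3$, where $0\le\zeta_0\le1$ is smooth, is supported in the interior of $\Omega_0\times I$, and equals $1$ near $(x_*,-2)$. Put
\[
X_k=\iint\zeta^2|\nabla U^k|^2,\qquad Y_k=\iint\zeta^2(Z^k)^{2+1/\sigma}.
\]
As $\sigma<1$, Young's inequality gives
\[
\iint(Z^k)^2\big(|\nabla\zeta|^2+\zeta|\pa_t\zeta|\big)\le C\iint(Z^k)^2\zeta_0^4\le Y_k+C .
\]
Testing the equations with $\zeta^2\pa_iH_2(U^k)$, we thus get $X_k\le C(Y_k+1)$. On the other hand, Step 2 and Lemma \ref{lem:int} give
\[
Y_k\le C\eps^{1/\sigma}(X_k+Y_k+1)+C'(\eps),
\]
where $C$ is independent of $\eps$ and $k$. We fix $\eps$ small and conclude that $X_k$ is bounded.

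Consequently $\nabla Z$ and $\nabla W$ are square integrable near $(x_*,-2)$. By Lemma \ref{lem:harnack}, so is the gradient of $W/Z=A(x/\sqrt{-t})$. This is impossible, since this function jumps from $a$ to $b$ across $\Sigma$.
\end{proof}

\subsection{Global existence and uniform-in-time bounds}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
Assume \eqref{L1}, and let $p\ge2$ be an integer. By Lemma \ref{lem:H},
\[
\frac d{dt}\intO H_p(u)+c\intO z^{p-2}|\nabla z|^2\le C\intO z^{p+1/\sigma}+C .
\]
By Lemma \ref{lem:vanish}, we may apply Lemma \ref{lem:int} on $\Omega$ with $\zeta=1$, with $\eps$ as small as we wish, and with $\rho_1$ independent of $t$. This yields
\[
\frac d{dt}\intO H_p(u)+\intO H_p(u)\le C_p\qquad\text{on }(0,T).
\]
Hence $z$ is bounded in $L^\infty(0,T;L^p(\Omega))$ for every $p<\infty$. Now
\[
\pa_tu_i-d_i\Delta u_i+u_i\le z+C(1+z)^\ell,
\]
and the right-hand side is bounded in $L^\infty(0,T;L^{n+1}(\Omega))$. The comparison principle and the $L^{n+1}$--$L^\infty$ estimate for the Neumann heat semigroup show that $u$ is bounded on $\Omega\times(0,T)$.

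Finally, \eqref{A2} gives $\frac d{dt}\intO z\le k_0|\Omega|+k_1\intO z$. If $T_{\max}$ were finite, \eqref{L1} would hold and $u$ would be bounded, which is a contradiction. If $k_0=k_1=0$ or $k_1<0$, then \eqref{L1} holds with $T=\infty$, and the uniform bound follows.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec3}

From now on $r>r_*$ and $\gamma=1/(r-1)$, so that $r>2$ and $0<\gamma<\sigma$. We place the singularity at $(x,t)=(0,0)$.

\subsection{Self-similar profiles}
For $t\le0$ and $(x,t)\ne(0,0)$ put
\[
S=|x|^2-t,\qquad\theta=|x|^2/S\in[0,1].
\]
We call $P$ the \emph{profile} of the function $S^{-\gamma}P(\theta)$. With $\mathsf D_\beta P=(1-\theta)P'-\beta P$, one computes
\begin{equation}\label{Ld}
\begin{gathered}
(\pa_t-d\Delta)\big(S^{-\gamma}P(\theta)\big)=S^{-\gamma-1}(L_dP)(\theta),\\
L_dP=\gamma P+\theta P'-d\,(4\theta\,\mathsf D_{\gamma+1}+2n)\mathsf D_\gamma P .
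\end{gathered}
\end{equation}
The coefficient of $P''$ in $L_dP$ is $-4d\theta(1-\theta)^2$, and $L_d$ raises the degree of a polynomial by at most one.

\begin{lemma}\label{lem:profile}
There are positive $P_1,P_2\in C^\infty([0,1])$ such that
\[
L_aP_1+L_bP_2<0\quad\text{and}\quad\Big(\frac{P_2}{P_1+P_2}\Big)'>0\qquad\text{on }[0,1].
\]
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing the interface.} By Lemma \ref{lem:kernel},
\[
A\Delta\mathcal F+\tfrac12\xi\cdot\nabla\mathcal F+(\tfrac n2-\gamma)\mathcal F=(\sigma-\gamma)\mathcal F>0,
\]
and $\Delta\mathcal F$ is continuous and vanishes on $|\xi|=\rho_0$. We modify $A$ and $\mathcal F$ in a thin shell around this sphere. We replace $A$ by a smooth radial function $\tilde A$, non-decreasing in $|\xi|$, and $\mathcal F$ by a smooth positive radial function $V$ which is close to $\mathcal F$ in $C^2$. If the shell is thin enough, the left-hand side above stays positive. Put
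\[
\omega=\exp\Big(-\int_0^{|\xi|}\frac{\rho\,d\rho}{2\tilde A(\rho)}\Big),\qquad W=V/\omega,\qquad Z=W/\tilde A .
\]
Then $\nabla W-\frac12\xi Z=\omega^{-1}\nabla V$, so that
\begin{equation}\label{sub}
\Delta W-\tfrac12\xi\cdot\nabla Z-\gamma Z=\frac1{\tilde A\omega}\Big(\tilde A\Delta V+\tfrac12\xi\cdot\nabla V+(\tfrac n2-\gamma)V\Big)>0 .
\end{equation}
Moreover, $W=O(|\xi|^{-2\sigma})$ at infinity.

\smallskip
\emph{Step 2: changing the tail.} By \eqref{Ld}, $L_bP(1)-P'(1)$ is a fixed multiple of $P(1)$. Hence $\tilde P=1+C(1-\theta)$ satisfies $L_b\tilde P(1)<0$ for large $C$. Let $\tilde W(\xi)$ be the value of $S^{-\gamma}\tilde P(\theta)$ at $(\xi,-1)$, and let $\mathscr A=b\Delta-\frac12\xi\cdot\nabla-\gamma$. There is $\rho_1$ such that $\tilde A=b$, $\mathscr AW>0$ and $\mathscr A\tilde W>0$ for $|\xi|\ge\rho_1$. Choose $\eps>0$ with $2\eps\tilde W<W$ on $|\xi|=\rho_1$. Since $\gamma<\sigma$, we have $\eps\tilde W>2W$ for large $|\xi|$.

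Let $\mathsf m(v_1,v_2)=\int\max\{v_1,hv_2\}\phi(h)\,dh$, where $\phi\in C_c^\infty(\frac12,2)$ is a probability density with mean $1$. On $(0,\infty)^2$ this function is smooth, convex, non-decreasing and homogeneous of degree one. It equals $\max\{v_1,v_2\}$ unless $\frac12<v_1/v_2<2$. For $|\xi|\ge\rho_1$ we replace $W$ by $\mathsf m(W,\eps\tilde W)$, and we keep the relation $Z=W/\tilde A$. The new $W$ is smooth, and the left-hand side of \eqref{sub} is still positive because
\[
\mathscr A\,\mathsf m(W,\eps\tilde W)\ge\pa_1\mathsf m\,\mathscr AW+\eps\,\pa_2\mathsf m\,\mathscr A\tilde W>0 .
\]

\smallskip
\emph{Step 3: splitting into two species.} The function $|t|^{-\gamma}Z(x/\sqrt{-t})$ now has a positive profile $P\in C^\infty([0,1])$, which equals $\eps\tilde P/b$ near $\theta=1$. Regard $\alpha=(\tilde A-a)/(b-a)$ as a function of $\theta$. It is smooth and non-decreasing, with values in $[0,1]$. By \eqref{sub} and the choice of $\tilde P$,
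\[
L_a((1-\alpha)P)+L_b(\alpha P)<0\qquad\text{on }[0,1].
\]
This strict inequality persists for $\alpha_\eta=(1-\eta)\alpha+\eta(1+\theta)/3$ with small $\eta>0$. We take $P_1=(1-\alpha_\eta)P$ and $P_2=\alpha_\eta P$.
\end{proof}

\subsection{Blow-up in bounded domains}
The next lemma is an application of the Lyapunov--Perron method. It needs no information on the stability of the self-similar solution.

\begin{lemma}\label{lem:transfer}
Let $f\in C^2(\R^m;\R^m)$ be quasi-positive and positively homogeneous of degree $r$. Suppose that there are positive $\pi_1,\dots,\pi_m\in C^\infty([0,1])$ with $L_{d_i}\pi_i=f_i(\pi)$ for all $i$. Then, on every smooth bounded domain, some solution of \eqref{sys} with positive continuous initial data blows up in finite time.
\end{lemma}

\begin{proof}
We may assume that $0\in\Omega$. Let $D=\operatorname{diag}(d_i)$. Since $\gamma r=\gamma+1$, the function $U=S^{-\gamma}\pi(\theta)$ solves $\pa_tU-D\Delta U=f(U)$ in $\R^n\times(-\infty,0)$. Put
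\[
\mathsf B=f'(U),\qquad\mathcal L=\pa_t-D\Delta-\mathsf B .
\]
Then $|\mathsf B|\le C/S$ and $\mathsf B(x/2,t/4)=4\mathsf B(x,t)$.

\smallskip
\emph{Step 1: a right inverse in $\R^n$.} For $\psi\in C_b(\R^n)^m$ let $M\psi=\Psi(\cdot/2,-1/4)$, where $\Psi$ is the mild solution of $\mathcal L\Psi=0$ with $\Psi(-1)=\psi$. By Duhamel's formula, $M$ is the sum of two operators. The first comes from the heat flow and has norm at most one. The second maps the unit ball to a bounded set of equi-Lipschitz functions which decay uniformly at infinity, so it is compact. Hence the spectrum of $M$ is discrete outside the closed unit disc. Choose $\beta\in(0,\gamma)$ such that $\tilde M=4^{-\beta}M$ has no spectrum on the unit circle. Let $\Pi_s$ and $\Pi_u$ be the spectral projections for the inside and the outside of this circle.

For $g$ on $\R^n\times(-1,0)$ put $\|g\|=\operatorname{ess\,sup}|t|^{1+\beta}|g|$. If $\mathcal L\Psi=g$, then by scaling the functions $\psi_k=4^{-k\beta}\Psi(2^{-k}\cdot,-4^{-k})$ satisfy
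\[
\psi_{k+1}=\tilde M\psi_k+h_k,\qquad\|h_k\|_\infty\le C\|g\|,
\]
where $h_k$ is a linear function of $g$ alone. This recursion has the bounded solution
\[
\psi_k=\sum_{0\le j<k}\tilde M^{k-1-j}\Pi_sh_j-\sum_{j\ge k}\tilde M^{k-1-j}\Pi_uh_j .
\]
Let $\mathcal Rg$ be the solution of $\mathcal L\Psi=g$ which starts from this $\psi_0$ at $t=-1$. The map $\mathcal R$ is linear, and parabolic estimates on the rescaled time intervals give
\begin{equation}\label{Rg}
|\mathcal Rg|+|t|^{1/2}|\nabla\mathcal Rg|\le C|t|^{-\beta}\|g\|\qquad\text{for }-\tfrac12\le t<0 .
\end{equation}

\smallskip
\emph{Step 2: an approximate right inverse in $\Omega$.} Let $0<T\le\frac12$. We now consider $g$ defined on $\Omega\times(-T,0)$ and extended by zero. Let $\mathcal Gg$ solve $(\pa_t-D\Delta)\mathcal Gg=g$ in $\Omega$, with Neumann conditions and zero data at $t=-T$. The Neumann semigroup satisfies $\|\nabla e^{s\Delta}\|_{L^\infty\to L^\infty}\le Cs^{-1/2}$. Hence $\mathcal G$ also obeys \eqref{Rg}, with $C$ independent of $T$.

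Take $\chi_0\in C_c^\infty(\Omega)$ with $0\le\chi_0\le1$ and $\chi_0=1$ near $0$. Take $\chi_1\in C^\infty(\overline\Omega)$ which vanishes near $0$ and equals $1$ on the support of $1-\chi_0$. The function
\[
\mathcal Sg=\chi_0\mathcal Rg+\chi_1\mathcal G\big((1-\chi_0)g\big)
\]
satisfies the Neumann conditions and $|\mathcal Sg|\le C|t|^{-\beta}\|g\|$. We have $\mathcal L\mathcal Sg=g+\mathcal Eg$, where $\mathcal Eg$ consists of the commutators of $D\Delta$ with $\chi_0$ and $\chi_1$, and of $-\chi_1\mathsf B\,\mathcal G((1-\chi_0)g)$. As $\chi_1\mathsf B$ is bounded, \eqref{Rg} gives $\|\mathcal Eg\|\le C\sqrt T\|g\|$.

\smallskip
\emph{Step 3: the nonlinear problem.} Let $\tilde U=\chi_0U+(1-\chi_0)(1,\dots,1)$. On $\Omega\times(-1,0)$ we have $c\le\tilde U_i\le C|t|^{-\gamma}$, and both $f'(\tilde U)-\mathsf B$ and $g_0=f(\tilde U)-(\pa_t-D\Delta)\tilde U$ are bounded. The function $u=\tilde U+\mathcal Sg$ solves the system if
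\[
g=g_0-\mathcal Eg+f(\tilde U+\mathcal Sg)-f(\tilde U)-\mathsf B\,\mathcal Sg .
\]
For $\|g\|\le1$, the bound $|f''(v)|\le C|v|^{r-2}$ and the identity $\gamma(r-2)=1-\gamma$ give
\[
|f'(\tilde U+\mathcal Sg)-\mathsf B|\le C+C|t|^{-1+\gamma-\beta}.
\]
So the right-hand side of the equation for $g$ is Lipschitz on the unit ball, with constant $C(\sqrt T+T^{\gamma-\beta})$. Also $\|g_0\|\le CT^{1+\beta}$. For small $T$, the contraction principle yields a solution with $\|g\|\le CT^{1+\beta}$.

Then $u(-T)=\tilde U(-T)+O(T)$ is continuous and positive if $T$ is small. By uniqueness of bounded solutions, $u$ is the non-negative classical solution with these data. Finally, $u_i(0,t)\ge c|t|^{-\gamma}-C|t|^{-\beta}\to\infty$ as $t\uparrow0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Relabel the species so that $d_1=a$ and $d_2=b$, and take $P_1,P_2$ from Lemma \ref{lem:profile}. The ratio $P_2/(P_1+P_2)$ is a diffeomorphism from $[0,1]$ onto a compact subinterval of $(0,1)$. On this interval we define $h_1,h_2$ by
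\[
h_i\Big(\frac{P_2}{P_1+P_2}\Big)=\frac{L_{d_i}P_i}{(P_1+P_2)^r}.
\]
Since $h_1+h_2<0$ there, these functions extend to elements of $C_c^\infty(0,1)$ with $h_1+h_2\le0$. For $i=1,2$ put
\[
f_i(u_1,u_2)=(u_1+u_2)^r\,h_i\Big(\frac{u_2}{u_1+u_2}\Big)\quad\text{on }(0,\infty)^2,\qquad f_i=0\quad\text{elsewhere}.
\]
These functions are quasi-positive, and they are of class $C^2$ because $r>2$. Lemma \ref{lem:transfer} applies to the system for $(u_1,u_2)$. If $m\ge3$, we add $f_3=-f_1-f_2\ge0$ and $f_i=0$ for $i>3$.
\end{proof}

\section{Detailed balanced networks}\label{sec4}

Let $r>r_*$ be an integer, so that $r\ge3$. In view of Lemma \ref{lem:transfer}, we have to find a detailed balanced network and positive profiles with $L_{d_i}\pi_i=f_i(\pi)$. We use polynomial profiles, which makes the problem finite dimensional.

Let $\PP_N$ be the space of real polynomials in $\theta$ of degree at most $N$. By the \emph{cone} of a set we mean the set of its non-negative linear combinations. We use two elementary facts.
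\begin{itemize}
\item A point is interior to a cone if and only if every non-zero linear functional which is non-negative on the generators is positive at this point.
\item An interior point is already interior to the cone of finitely many generators. It remains so when the point and these generators are slightly perturbed.
\end{itemize}

\subsection{Polynomial profiles}

\begin{lemma}\label{lem:poly}
There are polynomials $P_0,P_1,P_2$ such that $P_0,P_1,P_2$ and $L_bP_0$ are positive on $[0,1]$, and
\[
L_bP_0+L_aP_1+L_bP_2=0 .
\]
\end{lemma}

\begin{proof}
Start from the profiles of Lemma \ref{lem:profile}. Put $U_i=S^{-\gamma}P_i$ for $i=1,2$, and
\[
g=-S^{-\gamma-1}(L_aP_1+L_bP_2)>0,\qquad U_0(t)=\int_{-\infty}^te^{(t-t')b\Delta}g(t')\,dt' .
\]
The integral converges because $g\le C|t|^{-\gamma-1}$. Since $2\gamma<n$, the function $g$ is integrable near $(0,0)$, and elsewhere it is smooth up to $t=0$. Hence $U_0$ is smooth and positive on $\{t\le0\}\setminus\{(0,0)\}$. By scaling and radial symmetry, $U_0=S^{-\gamma}P_0$ with $P_0\in C^\infty([0,1])$. These three profiles have all the required properties, except that they need not be polynomials.

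The radial functions $z=U_0+U_1+U_2$ and $w=aU_1+b(U_0+U_2)$ satisfy $\pa_tz=\Delta w$ and $2t\pa_tw+x\cdot\nabla w=-2\gamma w$. From these identities one checks that
\[
v=\frac1{2-2\gamma}\Big(\frac{|x|^2z+2t\,x\cdot\nabla w}{n-2\gamma}+2tw\Big)
\]
satisfies $\pa_tv=w$. We have $v=S^{1-\gamma}P_v(\theta)$ with $P_v$ smooth. The function $\Delta v-z$ is independent of $t$ and tends to zero as $t\to-\infty$, so $\Delta v=z$. Thus
\[
U_1=\frac{b\Delta v-\pa_tv}{b-a},\qquad U_2=\frac{\pa_tv-a\Delta v}{b-a}-U_0 .
\]
Now approximate $P_v$ and $P_0$ by polynomials in $C^2([0,1])$, and redefine $U_1,U_2$ by these formulas. Their profiles are polynomials, and the strict inequalities persist. The required identity holds because $\pa_t-a\Delta$ and $\pa_t-b\Delta$ commute.
\end{proof}

We shall add catalysts to these three species. Each catalyst must in turn be sustained by the others, and the next lemma provides a finite family for which this is possible.

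\begin{lemma}\label{lem:cone}
There are $N,J\ge3$ and $p_1,\dots,p_J\in\PP_N$, all positive on $[0,1]$, with $p_1=P_1$, $p_2=P_2$, $p_3=1$ and $P_0\in\PP_N$, which have the following properties. Let $d_1=a$ and $d_j=b$ for $j\ne1$, and let $\mathcal C\subset\PP_{2N}$ be the cone of the products $p_ip_k$. Then
\begin{enumerate}[label=\normalfont(\roman*)]
\item $1$ is interior to the cone of $p_1,\dots,p_J$ in $\PP_N$;
\item $1$, $L_bP_0$ and all $L_{d_j}p_j+C_1p_j$ are interior to $\mathcal C$, for some $C_1>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $P_1$, $P_2$ and $L_bP_0$ are positive on $I=[-\delta,1+\delta]$. Let
\[
p_*=(\theta+\delta)(1+\delta-\theta)(1+h^2),
\]
where $h$ is a polynomial equal to $1$ at both endpoints of $I$. Then $\{p_*\ge0\}=I$. The values of $h'$ at the endpoints prescribe $p_*''$ there without changing $p_*'$, and the leading coefficient of $L_b$ is non-zero there. So we can arrange that $L_bp_*>0$ at both endpoints. Then $q_*=L_bp_*+C_*p_*$ is positive on $I$ for large $C_*$.

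Take $N\ge3$ larger than the degrees of all these polynomials, and fix a Euclidean norm on $\PP_N$. Let $\mathcal B$ be the closed $\eta$-neighbourhood of the convex hull of $1,P_1,P_2,L_bP_0,q_*$. Here $\eta$ is so small that all elements of $\mathcal B$ are positive on $I$. We claim that
\begin{equation}\label{claim}
\mathcal B\ \text{ lies in the interior of the cone of }\ \{qq':q,q'\in\mathcal B\}\cup\{p_*\}\ \text{ in }\PP_{2N}.
\end{equation}

Suppose not. Then there are $p\in\mathcal B$ and a functional $\Lambda\ne0$, non-negative on these generators, with $\Lambda(p)\le0$. The functional $q\mapsto\Lambda(pq)$ is non-negative on $\mathcal B$ and non-positive at the interior point $1$, so it vanishes on $\PP_N$. Hence, for each $q\in\mathcal B$, the functional $\Lambda(q\,\cdot)$ is non-negative on $\mathcal B$ and vanishes at $p$. Since $p$ belongs to a closed Euclidean ball contained in $\mathcal B$, all these functionals are proportional. The symmetric form $\Lambda(qq')$ on $\PP_N$ thus has rank one.

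As this form is non-negative on $\mathcal B\times\mathcal B$, it equals $\phi(q)\phi(q')$ for a functional $\phi\neq0$ which does not change sign on $\mathcal B$. So $\phi(1)\ne0$, and after normalization $\phi(1)=1$. Then
\[
\phi(\theta^{j+1})=\Lambda(\theta^{j+1})=\phi(\theta^j)\phi(\theta)\qquad\text{for }j<N,
\]
so $\Lambda$ is the evaluation at the real number $\theta_0=\phi(\theta)$. From $\Lambda(p_*)\ge0$ we get $\theta_0\in I$. Hence $\Lambda(p)=p(\theta_0)>0$, a contradiction. This proves \eqref{claim}.

Since $\mathcal B$ is compact, finitely many generators suffice in \eqref{claim}. Let the list $p_1,\dots,p_J$ consist of $P_1,P_2,1,p_*$, the factors $q,q'$ of these generators, and the vertices of a simplex in $\mathcal B$ around $1$. Then (i) holds, and $\mathcal B$ lies in the interior of $\mathcal C$. For $p_j\in\mathcal B$, the polynomial $p_j+C_1^{-1}L_{d_j}p_j$ is interior to $\mathcal C$ when $C_1$ is large. For $p_j=p_*$ we use $L_bp_*+C_1p_*=q_*+(C_1-C_*)p_*$.
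\end{proof}

\subsection{Construction of the network - Proof of Theorem \ref{th3}}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
Introduce species $X_0,\dots,X_J$, with $d_1=a$ and $d_j=b$ otherwise, and with profiles
\[
\pi_1=P_1,\qquad\pi_2=P_2,\qquad\pi_j=\eps p_j\ \ (j\ge3),\qquad\pi_0=P_0-\eps\sum_{j\ge3}p_j .
\]
Put $q_j=L_{d_j}\pi_j$. We fix $\eps>0$ so small that $\pi_0>0$ on $[0,1]$ and $q_0$ is interior to $\mathcal C$. By Lemma \ref{lem:poly}, the vector $q=(q_j)$ belongs to
\[
\mathcal V=\Big\{v\in(\PP_{2N})^{J+1}:\ \sum_{j=0}^Jv_j=0\Big\}.
\]
Below, $1\le i,k\le J$ and $0\le j\le J$, and $\ee_j$ is the $j$-th unit vector.

\smallskip
\emph{Step 1: irreversible bimolecular reactions.} We show that $q$ is interior, in $\mathcal V$, to the cone of the vectors $p_ip_k(\ee_j-\ee_i)$. A functional on $\mathcal V$ is a tuple $(\Lambda_j)$ of functionals on $\PP_{2N}$, which we may normalize by $\Lambda_3=0$. Suppose that it is non-negative on the generators:
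\begin{equation}\label{dual}
\Lambda_j(p_ip_k)\ge\Lambda_i(p_ip_k)\qquad\text{for all }i,j,k .
\end{equation}
The case $j=3$ says that $\Lambda_i(p_i\,\cdot)\le0$ on the cone of the $p_k$. The case $(i,j,k)=(3,l,l)$ says that $\Lambda_l(p_l\cdot1)\ge0$ for $l\ge1$. By Lemma \ref{lem:cone}(i), it follows that $\Lambda_i(p_i\,\cdot)=0$ on $\PP_N$. Now \eqref{dual} shows that every $\Lambda_j$ is non-negative on $\mathcal C$. Therefore
\[
\sum_{j=0}^J\Lambda_j(q_j)=\Lambda_0(q_0)+\sum_{i=1}^J\Lambda_i(q_i+C_1\pi_i)>0
\]
by Lemma \ref{lem:cone}(ii), unless all $\Lambda_j$ vanish. This proves the assertion.

We can consequently fix a large integer $K$ such that $q$ is also interior to the cone of the perturbed vectors
\begin{equation}\label{lossy}
p_ip_k\Big(\frac K{K+1}\ee_j+\frac1{K+1}\ee_0-\ee_i\Big).
\end{equation}

\smallskip
\emph{Step 2: reactions which lower an energy.} Add species $Y_0,\dots,Y_K$ with diffusion coefficient $b$ and constant profile $\eps'>0$. Consider the reactions
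\begin{align*}
X_i+X_k+Y_l&\longrightarrow X_j+X_k+Y_{l-1},&&1\le l\le K,\tag{R1}\\
X_i+X_k+Y_0&\longrightarrow X_0+X_k+Y_K,\tag{R2}\\
X_i+X_k+Y_0&\longrightarrow Y_l+X_k+Y_0,&&0\le l\le K,\tag{R3}\\
Y_l+2Y_0&\longrightarrow X_0+2Y_0,&&0\le l\le K,\tag{R4}
\end{align*}
with $r-3$ further molecules of $Y_0$ on both sides. Define a vector $\mathsf e$ of energies by
\[
\mathsf e(X_0)=0,\qquad\mathsf e(Y_l)=l+1,\qquad\mathsf e(X_i)=K+2\quad(i\ge1).
\]
Each of the reactions $y\to y'$ above satisfies $\mathsf e\cdot(y-y')\ge1$.

Let $\mathcal V'\supset\mathcal V$ be the analogue of $\mathcal V$ for the enlarged list of species. Let $\mathcal K\subset\mathcal V'$ be the cone of the vectors $\pi^y(y'-y)$. The monomial $\pi^y$ is a positive multiple of $p_ip_k$ in (R1)--(R3), and of $1$ in (R4). So $\mathcal K$ depends neither on $\eps'$ nor on $\pi_0$.

For fixed $i,j,k$, the average of the $K$ reactions (R1) and the reaction (R2) gives the vector \eqref{lossy}. Hence $\mathcal K$ contains a neighbourhood of $q$ in $\mathcal V$. Next, (R3) and (R4) produce any element of $\mathcal C-\R_+=\PP_{2N}$ in the component $Y_l$, and they leave the other $Y$-components unchanged. So $\mathcal K$ projects onto $\mathcal V'/\mathcal V$. A functional which is non-negative on $\mathcal K$ and vanishes at $q$ must therefore vanish, first on $\mathcal V$ and then on $\mathcal V'$. Thus $q$ is interior to $\mathcal K$.

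Now subtract $(K+1)\eps'$ from $\pi_0$. Let $q'$ be the vector of the polynomials $L_d\pi$, taken over all species. Then $q'\in\mathcal V'$, and $q'\to q$ as $\eps'\to0$. We fix $\eps'$ so small that $\pi_0>0$ on $[0,1]$ and $q'$ is interior to $\mathcal K$.

\smallskip
\emph{Step 3: the reverse reactions.} Each product complex $y'$ contains at most two $X$-molecules, so $\pi^{y'}\in\PP_{2N}$. For small $\eta>0$, the vectors
\[
\big(\pi^y-\eta^{\,\mathsf e\cdot(y-y')}\pi^{y'}\big)(y'-y)\in\mathcal V'
\]
are small perturbations of the generators of $\mathcal K$. Hence $q'$ is a combination of them with coefficients $k_{y,y'}\ge0$. We discard the reactions with $k_{y,y'}=0$ and put
\[
f(u)=\sum k_{y,y'}\big(u^y-\eta^{\,\mathsf e\cdot(y-y')}u^{y'}\big)(y'-y).
\]
This nonlinearity is of the form \eqref{MA}. Every term vanishes when each species $X$ has the concentration $\eta^{\,\mathsf e(X)}$, so the network is detailed balanced. Moreover, $f$ is a quasi-positive homogeneous polynomial map of degree $r$, and $f(\pi)=q'$. Lemma \ref{lem:transfer} completes the proof.
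\end{proof}

\end{document}
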